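\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\LL{\mathbb{L}}
\newcommand\Qbar{\overline{\QQ}}
\newcommand\OO{\mathcal{O}}
\newcommand\HH{\mathrm{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}

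\title[Plane curves]{Plane curves: Degenerations, monodromy, and a polynomial Shafarevich bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G30 (11G35, 11J87, 14H50, 14D07, 14J17)}

\begin{document}

\begin{abstract}
We count smooth plane curves of any given degree $d\geq 4$ over a number field with good reduction outside a finite set $S$. On a dense open subset of the moduli space, which contains every curve whose Jacobian has endomorphism ring $\ZZ$, their number is bounded by a polynomial in the norm of $S$ and the discriminant of the field. With a suitable level structure the bound depends only on the number of places involved. The proof uses the Subspace Theorem and Donaldson's diagonalisation theorem, and is independent of Faltings's theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The finiteness theorem of Hermite and Minkowski has a quantitative form: the number of fields of given degree unramified outside a set of primes $S$ is at most a fixed power of the product $N_S$ of those primes. Shafarevich's conjecture, proved by Faltings \cite{Fal83}, is the analogous finiteness statement for curves with good reduction outside $S$. Faltings's argument can be made to bound the number of such curves \cite{Szp85}, but the resulting bounds are far from polynomial in $N_S$.

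Polynomial bounds are available when the problem reduces to classical Diophantine equations, as in the following cases:
\begin{itemize}
\item Elliptic curves \cite{BS96,HV06}.
\item Curves described by binary forms, such as hyperelliptic curves, through the $S$-unit equation \cite{Eve84,BEG04}.
\item Plane quartics, through del Pezzo surfaces and the $S$-unit equation \cite{Sch85,Eve84}.
\end{itemize}
Javanpeykar and Loughran \cite{JL17} formulated the Shafarevich conjecture for complete intersections, and proved it in Hodge level at most one. For plane curves of degree at least $4$ their proof rests on Faltings's theorem. No reduction to unit equations seems to be known for plane curves of large degree. We obtain a polynomial bound for these curves in every degree, away from a proper closed subset of the moduli space.

\begin{theorem}\label{thm:main}
Let $d\geq4$. The moduli space of smooth plane curves of degree $d$ has a dense open subset $\Omega_d$, containing every curve whose Jacobian has geometric endomorphism ring $\ZZ$, with the following property.

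Let $K$ be a number field of discriminant $D_K$, let $S$ be a finite set of finite places of $K$, and let $N_S$ be the product of their norms. The number of $K$-isomorphism classes of plane curves in $\Omega_d$ over $K$ with good reduction outside $S$ is at most
\[
(2|D_K|N_S)^{C},
\]
where $C$ depends only on $d$ and $[K:\QQ]$.
\end{theorem}

As in \cite{JL17}, \emph{good reduction} at $v$ means that in suitable coordinates the curve reduces to a smooth plane curve. Summing over $S$, we see for example that at most $(2B)^{C+1}$ curves in $\Omega_d$ are defined by ternary forms over $\ZZ$ with discriminant of absolute value at most $B$.

The dependence on the size of the primes in $S$ comes only from counting number fields. Once a level structure is fixed we get a bound of the same shape as Evertse's bound for the $S$-unit equation \cite{Eve84}. For a ternary form $F$ of degree $d$ we write
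\[
X_F:\ F=0\ \subset\PP^2,\qquad Z_F:\ w^d=F\ \subset\PP^3.
\]

\begin{theorem}\label{thm:uniform}
There are integers $m$ and $C$, depending only on $d$, with the following property. Let $K$ be any number field, let $S$ be a finite set of finite places, and let $s$ be the number of places which are infinite or lie in $S$. Consider the forms $F$ over the ring of $S$-integers with unit discriminant, such that $X_F$ lies in $\Omega_d$ and the absolute Galois group of $K$ acts trivially on $\HH^1(X_{F,\bar K},\ZZ/m)$ and $\HH^2(Z_{F,\bar K},\ZZ/m)$. Then the curves $X_F$ fall into at most $C^s$ isomorphism classes.
\end{theorem}

We now describe the proofs. The moduli space of smooth plane curves is affine, and we must count its integral points. Corvaja and Zannier \cite{CZ02,CZ04} showed that the Subspace Theorem controls integral points when the boundary has many components, and for curves they used \'etale covers to create such components. The method was developed further in \cite{Lev09,RV20}, and was combined with large fundamental groups in \cite{AM22,GFP23}. Level covers are also used in \cite{ELV23,BM22}, to count integral points of bounded height.

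The Subspace Theorem only places the points on proper subvarieties, about which one knows nothing except their degree. We therefore need the boundary of \emph{every} subvariety meeting $\Omega_d$ to break up in level covers, uniformly in families. This is Theorem \ref{thm:monodromy}. It is easy along a boundary divisor where the curves acquire nodes. The difficulty is that plane curves also degenerate to smooth curves which are not planar (see \cite{DS24}), and the Jacobian need not notice this.

Our main geometric result is that the surface $Z_F$ detects the degenerations missed by the Jacobian (Propositions \ref{prop:model} and \ref{prop:period}). In such a degeneration $\PP^2$ acquires a rational singularity whose Milnor fibre is a rational homology ball. Donaldson's theorem shows that the cyclic cover remains normal. This yields a vanishing cycle, unique up to scalars in its eigenspace, on which a distinguished $2$-form has non-zero period. No classification of smooth limits is needed. Cyclic covers were used to study hypersurfaces by Carlson--Toledo \cite{CT99} and Kond\=o \cite{Kon00}. Normal degenerations of $\PP^2$ are studied in \cite{Man91,Hac04}, and gauge theory is applied to rational homology ball smoothings and to cuspidal curves in \cite{SSW08,BL14}.

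To count, we construct auxiliary functions satisfying an inequality whose constants do not depend on the height of the subvariety (Proposition \ref{prop:aux}). This one inequality handles the large points through the quantitative Subspace Theorem, and the remaining ones through a gap principle.

We stress what is not proved here. The curves outside $\Omega_d$ are finite in number by Faltings's theorem, but we do not bound that number. We also prove no new case of the conjecture \cite[Conj.~1.4]{JL17} in dimension at least two, where Lawrence and Venkatesh \cite{LV20} have shown non-density for hypersurfaces of large dimension and degree.

\subsection*{Outline of the paper}
Section \ref{sec:geometry} studies degenerations of plane curves and ends with Theorem \ref{thm:monodromy}. In Section \ref{sec:aux} we construct the auxiliary functions, and in Section \ref{sec:count} we use them to count integral points. Theorems \ref{thm:main} and \ref{thm:uniform} are deduced in Section \ref{sec:proofs}.

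\begin{con}
We fix $d\geq4$. The discriminant of a ternary form is denoted by $\Delta$; it has degree $3(d-1)^2$. Absolute values on a number field $K$ are normalised so that the product formula holds and $h(x)=\sum_v\log\max(1,|x|_v)$ is the absolute logarithmic height. We write $\OO_S$ for the ring of $S$-integers, $\bar S$ for the union of $S$ with the infinite places, and $s=\#\bar S$. Note that $[K:\QQ]\leq 2s$. Endomorphism rings of Jacobians are always geometric.
\end{con}

\section{The geometry of plane curves}\label{sec:geometry}

\subsection{Cyclic covers and level structure}\label{sec:level}
Let $F$ be a form with $\Delta(F)\neq0$. The group $\mu_d$ acts on $Z_F$ by scaling $w$. The holomorphic $2$-forms on $Z_F$ correspond, by taking residues, to polynomials of degree $d-4$. Let $\omega_F$ be the form corresponding to $w^{d-4}$, and let $\chi$ be the character by which $\mu_d$ acts on it. Then
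\begin{equation}\label{eq:line}
\HH^{2,0}(Z_F)_\chi=\CC\,\omega_F.
\end{equation}

Let $U$ be the affine variety over $\QQ$ of forms with $\Delta(F)=1$. It carries the $\SL_3$-equivariant local system
\[
\LL=\HH^1(X_F,\ZZ)\oplus\HH^2(Z_F,\ZZ).
\]
For $m\geq3$ a power of $3$, let $U_m\to U$ be the finite \'etale cover parametrising bases of $\LL/m\LL$. The stabiliser of $F$ in $\SL_3$ is finite and acts faithfully on $Z_F$, hence on $\HH^2(Z_F,\ZZ)$ by \cite[Prop.~2.16]{JL17}, hence on $\LL/3\LL$. So $\SL_3$ acts freely on $U_m$. The orbits are closed, as smooth forms are stable. Therefore $M_m=U_m/\SL_3$ is a smooth affine variety, possibly disconnected, and $U_m\to M_m$ is a torsor.

We put $M=M_3$. The local system $\LL$ descends to $M$, and Zariski locally on $M$ there is a universal form $F$. Each $M_m\to M$ is a torsor under a constant finite group, and $M$ is finite and surjective over the moduli space of smooth plane curves.

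Fix generators $x_1,\ldots,x_\nu$ of the $\QQ$-algebra $\OO(M)$ which are integral over the ring of $\SL_3$-invariants with integer coefficients. We measure degrees and heights using the embedding $x:M\to\mathbb A^\nu$. For any absolute value we write $|x|=\max(1,|x_1|,\ldots,|x_\nu|)$.

\subsection{Monodromy of subvarieties}
For an irreducible subvariety $Y\subset M_\CC$, let $\mathbf G_Y$ be the identity component of the Zariski closure of the monodromy of $\LL$ on the smooth locus of $Y$. We use the following results of Deligne \cite[\S\S4.1--4.2]{Del71}. The group $\mathbf G_Y$ is semisimple. Its invariants in any tensor construction on $\LL$ form a constant sub-Hodge structure, over a finite \'etale cover of a resolution of $Y$.

\begin{lemma}\label{lem:hodge}
Suppose that $\dim Y\geq1$.
\begin{enumerate}
\item If some point of $Y$ has Jacobian with endomorphism ring $\ZZ$, then $\mathbf G_Y$ acts irreducibly on $\HH^1(X_F,\CC)$.
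\item At a smooth point $F$ of $Y$, every $\mathbf G_Y$-invariant hyperplane in $\HH^2(Z_F,\CC)_\chi$ contains $\omega_F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $A$ be the commutant of $\mathbf G_Y$ in $\End\HH^1(X_F,\QQ)$. It is a semisimple algebra with a constant Hodge structure of weight $0$. The circle group acts on $A$ by algebra automorphisms, so it fixes the centre. The centre therefore consists of Hodge classes, and equals $\QQ$ by assumption. Thus $\HH^1(X_F,\CC)=W\otimes W'$, with $W$ irreducible and $A_\CC=\End W'$.

The Hodge grading preserves $A_\CC$, so it is the tensor product of gradings on $W$ and $W'$. Only two Hodge types occur, so one of these gradings is concentrated in a single degree. If the grading on $W'$ is not, then the Hodge structure on $\HH^1$ is determined by that on $A$, and is constant. This contradicts the Torelli theorem. Hence $A$ consists of Hodge classes, and $A=\QQ$.

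(2) Write $\HH^2(Z_F,\CC)_\chi=I\oplus I'$, where $I$ is the space of invariants and $I'$ is its invariant complement. This decomposition respects Hodge types. As $\mathbf G_Y$ has no characters, every invariant hyperplane contains $I'$. If such a hyperplane omits $\omega_F$, then $\omega_F\in I$ by \eqref{eq:line}, so the line $\CC\omega_F$ is flat along $Y$.

On the other hand, the tangent space of $M$ at $F$ is the degree $d$ part of the Jacobian ring $R_F$. By \cite{Gri69}, the derivative of $\CC\omega_F$ in the direction $G$ is a non-zero multiple of the class of $Gw^{d-4}$ in the Jacobian ring $R_F\otimes\CC[w]/(w^{d-1})$ of $Z_F$. This is non-zero when $G\neq0$, a contradiction.
\end{proof}

\subsection{Smooth limits}
We next place a smooth limit of plane curves on a normal degeneration of the plane.

\begin{proposition}\label{prop:model}
Let $R$ be a discrete valuation ring essentially of finite type over $\CC$. Let $X$ be a smooth plane curve of degree $d$ over its fraction field, whose stable reduction is smooth. After a finite extension of $R$ there is a flat projective model $\cQ$ of $\PP^2$ with the following properties. Here $\cX$ and $H$ are the closures of $X$ and of a line, and $Q$ and $X_0$ are the geometric special fibres of $\cQ$ and $\cX$.
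\begin{enumerate}
\item The surface $Q$ is normal and $\chi(\OO_Q)=1$. The divisor $\cX$ is ample, smooth over $R$, and contained in the smooth locus of $\cQ/R$. Moreover $\cX\sim dH$ and $K_{\cQ}\sim-3H$.
\item Let $\tilde Q\to Q$ be a resolution. If $Q$ has a non-rational singularity, then the image of $\HH^1(\tilde Q)\to\HH^1(X_0)$ is a non-zero proper subspace.
\end{enumerate}
\end{proposition}
\begin{proof}
After a finite extension, the pair $(\PP^2,X)$ has a stable model $(\cP,\cX)$ (see \cite[Ch.~2]{Kol23}). This means that the special fibre $P_0$ is reduced, $(\cP,\cX+P_0)$ is log canonical, and $K_\cP+\cX$ is ample. By adjunction, the normalisation of $\cX$ is the stable model of $X$. Its special fibre is thus a smooth curve of the same genus $g$ as $X$, mapping birationally onto $X_0=\cX\cap P_0$. The degree of $K_\cP+\cX$ on this curve is $2g-2$, so the different of $(P_0,X_0)$ on it vanishes. For a semi-log canonical surface pair, the different is positive over every singular point of $P_0$ or $X_0$ lying on $X_0$ (see \cite[\S\S3.3, 4.1]{Kol13}). Hence $\cP$ and $\cX$ are smooth over $R$ along $X_0$.

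The line bundle $\OO(\cX)|_\cX$ has degree $d^2$ on the fibres, so it is ample. For large $j$ the maps $\HH^1(\OO((j-1)\cX))\to\HH^1(\OO(j\cX))$ are therefore surjective, and so eventually bijective. Then all sections of $\OO(j\cX)|_\cX$ extend, and $\cX$ is semiample. Let $\cP\to\cQ$ be the associated contraction. It is an isomorphism near $\cX$ and on the generic fibre, $\cQ$ is normal, and $\cX$ is ample on $\cQ$.

The special fibre $Q$ is smooth along the connected ample curve $X_0$ and has no embedded points. So it is integral, with finitely many singular points. The only vertical prime divisor is principal, whence $\cX\sim dH$ and $K_\cQ\sim-3H$. The normalisation $Q'$ of $Q$ has ample anticanonical class, so $h^2(\OO_{Q'})=0$. Thus
\[
1=\chi(\OO_Q)\leq\chi(\OO_{Q'})=1-h^1(\OO_{Q'}).
\]
It follows that $Q=Q'$ and $h^1(\OO_Q)=h^2(\OO_Q)=0$. This proves (1).

For (2), we may assume that $\pi:\tilde Q\to Q$ factors through the component of $P_0$ containing $X_0$. By the Leray spectral sequence $\tilde Q$ is irregular. As $X_0$ is nef and $K\cdot X_0<0$, the surface $\tilde Q$ is ruled over a curve $C$ of positive genus, and $\HH^1(\tilde Q)=\HH^1(C)$. Let $f$ be a general fibre. Since $g\geq3$, it suffices by the Hurwitz formula to show that $X_0\cdot f\geq2$.

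Write $\pi^*K_Q=K_{\tilde Q}+\Theta$. An exceptional curve which dominates $C$ is irrational, so by adjunction on the minimal resolution its coefficient in $\Theta$ is at least $1$. From $\pi^*K_Q\cdot f<0$ we get $\Theta\cdot f<2$. Hence the reduced exceptional divisor has degree at most $1$ on $f$. The pull-back of $K_\cP+\cX$ to $\tilde Q$ is $K_{\tilde Q}+X_0+\Theta'$, where $\Theta'$ is $\pi$-exceptional with coefficients at most $1$. It has positive degree on $f$, so $-2+X_0\cdot f+1>0$, as required.
\end{proof}

\subsection{Rational singularities}\label{sec:rational}
In this subsection $\cQ$ is a family over a disc, with coordinate $t$, which has fibre $\PP^2$ for $t\neq0$ and satisfies Proposition \ref{prop:model}(1). We assume that all singularities of $Q$ are rational.

Let $B_p\subset\PP^2$ be the Milnor fibre of a singular point $p$. It is disjoint from the ample curve $X_t$, so its intersection form vanishes. Its boundary, the link of $p$, is a rational homology sphere, so this form is also non-degenerate. Thus $b_2(B_p)=0$. As $B_p$ has the homotopy type of a $2$-complex, $\HH^1(B_p,\QQ)$ injects into the cohomology of the link. Hence $B_p$ is a rational homology ball.

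We use Donaldson's theorem \cite{Don87}: if the intersection form of a closed oriented smooth $4$-manifold is definite, then it is diagonalisable over $\ZZ$. In particular, if the form is negative definite of rank $n$, then every spin$^c$ structure has $c_1^2\leq-n$.

\begin{lemma}\label{lem:CM}
The sheaf $\OO_\cQ(jH)$ is Cohen--Macaulay for every $j\in\ZZ$.
\end{lemma}
\begin{proof}
This sheaf is reflexive and flat over the disc. Its restriction to $Q$ is torsion free, has Euler characteristic $(j+1)(j+2)/2$, and has finite colength in its reflexive hull $\mathcal F$. We must show that the colength is zero, that is, that $\chi(\mathcal F)\leq(j+1)(j+2)/2$.

Choose a resolution $\pi:\tilde Q\to Q$, isomorphic over the smooth locus, on which $\mathcal L=\pi^*\mathcal F/\text{torsion}$ is invertible. Then $\pi_*\mathcal L=\mathcal F$. Also $R^1\pi_*\mathcal L=0$, because $\mathcal L$ is relatively globally generated and the singularities are rational. So $\chi(\mathcal F)=\chi(\mathcal L)$.

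Let $n_p$ be the number of exceptional curves over $p$. Put $c=K_{\tilde Q}-2c_1(\mathcal L)$, and let $c_p$ be its orthogonal projection to the rational span of these curves. Then $c^2=(2j+3)^2+\sum_pc_p^2$. Since the $B_p$ are rational homology balls, $b_1(\tilde Q)=0$ and $b_2(\tilde Q)=1+\sum_pn_p$. Noether's formula gives $K_{\tilde Q}^2=9-\sum_pn_p$. By Riemann--Roch,
\[
\chi(\mathcal L)=1+\frac{c^2-K_{\tilde Q}^2}{8}=\frac{(j+1)(j+2)}2+\frac18\sum_p(c_p^2+n_p).
\]

Now glue a neighbourhood of $\pi^{-1}(p)$ to $B_p$, with the orientation of $B_p$ reversed. We obtain a closed $4$-manifold with negative definite intersection form of rank $n_p$. On the first piece take the canonical spin$^c$ structure twisted by $\mathcal L$, and on $B_p$ take the canonical one twisted by $\OO_{\PP^2}(j)$. These agree on the link, because near the link $\cQ$ is smooth over the disc and $\OO_\cQ(jH)$ is invertible. The glued structure has $c_1^2=c_p^2$. Hence $c_p^2+n_p\leq0$ by Donaldson's theorem, which proves the lemma.
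\end{proof}

Let $Z_t$ be the cyclic cover of $\PP^2$ of degree $d$ branched along $X_t$, and let $\omega_t$ be its distinguished $2$-form. Let $\tilde B_p\subset Z_t$ be the inverse image of $B_p$.

\begin{proposition}\label{prop:period}
Let $p$ be a singular point of $Q$. For small $t\neq0$, the kernel of
\[
\HH^2(Z_t,\CC)_\chi\to\HH^2(\tilde B_p,\CC)_\chi
\]
is a hyperplane which does not contain $\omega_t$.
\end{proposition}
\begin{proof}
The surfaces $Z_t$ are the general fibres of the cyclic cover
\[
\cZ=\Spec_\cQ\bigoplus_{j=0}^{d-1}\OO_\cQ(-jH)
\]
defined by $\cX\sim dH$. This cover is \'etale away from $\cX$ and the singular points of $Q$. By Lemma \ref{lem:CM} the central fibre $Z_0$ is Cohen--Macaulay. It has isolated singularities, so it is normal. The Milnor fibre of a smoothing of a normal surface singularity has $b_1=0$ \cite{GS83}. Hence $\HH^1(\tilde B_p,\CC)=0$. The group $\mu_d$ acts freely on $\tilde B_p$, and the quotient has Euler characteristic $1$. So each eigenspace of $\HH^*(\tilde B_p,\CC)$ has Euler characteristic $1$, and
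\[
\dim\HH^2(\tilde B_p,\CC)_\chi\leq1.
\]

It remains to show that $\omega_t$ is not exact on $\tilde B_p$. The relative canonical class of $\cZ$ is $d-4$ times the reduced ramification divisor. After rescaling by a function of $t$, the forms $\omega_t$ therefore fit together to a generator $\omega$ of the relative dualising sheaf near a point $\tilde p$ above $p$.

Suppose first that $p$ is a quotient singularity. Our smoothing is $\QQ$-Gorenstein with Milnor number $0$. By \cite[\S3]{KSB88}, the germ $(\cQ,p)$ is the quotient by $\mu_r$ of
\[
\xi\eta=z^r+a(t),
\]
for some $r\geq2$ and some function $a\neq0$ with $a(0)=0$. The link of this threefold is simply connected, so it maps to $(\cZ,\tilde p)$. The form $\omega$ pulls back to $u\,d\xi\wedge dz/\xi$, with $u$ a unit. Consider the vanishing sphere lying over the segment joining two roots $z_1,z_2$ of $z^r+a(t)$. Rescaling the coordinates shows that its period is $\pm2\pi i(z_1-z_2)(u(0)+o(1))$, which is non-zero.

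Suppose now that $p$ is not a quotient singularity. Then $\tilde p$ is not a canonical singularity of $Z_0$. After a base change, take a semistable resolution of $(\cZ,\tilde p)$. Its central fibre consists of a resolution $V_0$ of $(Z_0,\tilde p)$ and of compact surfaces $V_1,\ldots,V_l$. Let $a_i$ be the order of $\omega$ along $V_i$, as a section of the relative dualising sheaf, so that $a_0=0$. If $a_i>0$ for all $i\geq1$, then $\omega|_{V_0}$ has no poles along the double curves, and $\tilde p$ is canonical. So the least of the $a_i$ is attained for some $i\geq1$. Then $t^{-a_i}\omega$ restricts to a non-zero $2$-form on $V_i$ with logarithmic poles along the double curves. Such a form is not exact on the complement of those curves \cite[Cor.~3.2.13]{Del71}. A $2$-cycle on which it has non-zero period moves into the nearby fibres, where it lies in $\tilde B_p$ and has non-zero $\omega_t$-period.
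\end{proof}

\subsection{Monodromy at infinity}
\begin{definition}
A \emph{family} is an irreducible variety $B$ over $\Qbar$, together with an irreducible closed subvariety $\cY\subset M\times B$ whose geometric fibres $Y_b$ are irreducible of the same dimension $e\geq1$. We write $\Gamma$ for the monodromy group of $\LL$ on the smooth locus of $\cY$, and $\Gamma_0$ for the normal subgroup coming from the smooth locus of a general fibre. We always shrink $B$ so that every fibre has monodromy group $\Gamma_0$. The family is \emph{simple} if $\mathbf G_{Y_b}$ acts irreducibly on $\HH^1(X_F,\CC)$.
\end{definition}

Let $E$ be a prime divisor on a smooth birational model of $\cY$. Its \emph{decomposition group} $\Gamma_E\subset\Gamma$ is the monodromy group of a punctured tubular neighbourhood of a small dense open subset of $E$. It is defined up to conjugacy. In any cover of $\cY$ given by a finite quotient of $\Gamma$, the image of $\Gamma_E$ is the stabiliser of a prime divisor above $E$. We allow $E$ to lie over the boundary of $B$; this case is the source of the uniformity in our bounds.

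\begin{theorem}\label{thm:monodromy}
Let $\cY\to B$ be a simple family, and let $E$ be a prime divisor along which some $x_i$ has a pole. Then the Zariski closure of $\Gamma_E$ contains no subgroup of finite index in $\Gamma_0$.
\end{theorem}
\begin{proof}
Suppose otherwise. Then every subspace which is invariant under a subgroup of finite index in $\Gamma_E$ is invariant under $\mathbf G_{Y_b}$. We may thus pass freely to finite extensions of the local ring $R$ of $E$. We spread all models over $R$ out to a neighbourhood of a dense open subset of $E$.

Assume first that the stable reduction of $X_F$ along $E$ is singular. If it has a non-separating node, then the vanishing cycles span a non-zero isotropic subspace of $\HH^1(X_F,\CC)$. If not, it has at least two components of positive genus, and each gives a summand of $\HH^1(X_F,\CC)$. In both cases a subgroup of finite index in $\Gamma_E$ preserves a non-zero proper subspace. This contradicts simplicity.

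So the stable reduction is smooth, and Proposition \ref{prop:model} applies. If $Q$ has a non-rational singularity, then part (2) of that proposition gives a non-zero proper local subsystem of $\HH^1$ on a dense open subset of $E$. This again contradicts simplicity. If $Q$ is smooth, then it is a del Pezzo surface of degree $9$, so $X_0$ is a smooth plane curve. As $M$ is finite over the moduli space of such curves, no $x_i$ has a pole along $E$, contrary to assumption.

Hence $Q$ has a singular point $p$, and all its singularities are rational. We may assume that $p$ is defined over the residue field of $R$. By the constructibility of nearby cycles, after shrinking $E$ the maps $\HH^2(Z_F,\CC)_\chi\to\HH^2(\tilde B_p,\CC)_\chi$ form a morphism of local systems on a punctured tubular neighbourhood of $E$. Apply Proposition \ref{prop:period} to a general disc transversal to $E$. The kernel is then a hyperplane, which omits $\omega_F$ on a non-empty open part of the neighbourhood. This part contains smooth points of fibres $Y_b$, and the hyperplane is $\mathbf G_{Y_b}$-invariant. This contradicts Lemma \ref{lem:hodge}(2).
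\end{proof}

\section{Auxiliary functions on level covers}\label{sec:aux}
We now turn Theorem \ref{thm:monodromy} into an inequality. The point to note is that the constants $c_v$ below do not depend on $b'$.

\begin{proposition}\label{prop:aux}
Let $\cY\to B$ be a simple family. After shrinking $B$, there exist a level $m$, a finite surjection $B'\to B$, a closed subvariety $\cY'\subset M_m\times B'$, a vector $g=(g_1,\ldots,g_n)$ of functions on $M_m$ integral over $\ZZ[x]$, and matrices $A_1,\ldots,A_q\in\SL_n(\OO(B'))$, with the following properties.
\begin{enumerate}
\item If $b'\in B'$ lies over $b$, then the fibre $Y'_{b'}$ is irreducible and maps onto $Y_b$, and the $g_i$ are linearly independent on it.
\item On $\cY'$, the functions $1,x_1,\ldots,x_\nu$ are $\OO(B')$-linear combinations of the $g_i$.
\item Let $K$ be a number field over which these data are defined. For every $(y',b')\in\cY'(K)$ and every place $v$,
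\begin{equation}\label{eq:key}
\min_{1\leq j\leq q}\ \prod_{i=1}^n\big|(A_j(b')g(y'))_i\big|_v\leq\frac{c_v}{|x(y')|_v}.
\end{equation}
Here $c_v\geq1$ is independent of the point, and $\sum_v\log c_v$ is bounded independently of $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the level.}
Choose a smooth projective birational model $\bar Y$ of $\cY$ which maps to a compactification of $B$, and on which $(1:x_1:\cdots:x_\nu)$ is a morphism. We may assume that the pull-back $D$ of the hyperplane at infinity has simple normal crossings support. Let $a$ be the sum of the multiplicities of $D$. Choose a very ample divisor $L$ such that $L-E$ is ample for every component $E$ of $D$. Let $Y_\eta$ be the generic fibre of $\bar Y$ over $B$, and choose $c_1$ with
\begin{equation}\label{eq:c1}
h^0(Y_\eta,k(3aL+2D))\leq c_1k^e\quad\text{for all }k\geq1.
\end{equation}

For a level $m$, let $\pi:\bar Y'\to\bar Y$ be the normalisation of $\bar Y$ in a component of the pull-back of $M_m\to M$. This is a Galois cover, \'etale outside $D$, whose group is the image of $\Gamma$ modulo $m$. Let $G_0$ be the image of $\Gamma_0$. By the local structure of covers branched along a normal crossings divisor, the prime divisors $E'$ above a given $E$ are pairwise disjoint.

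The size of the $G_0$-orbit of $E'$ does not depend on the choice of $E'$, and is non-decreasing in $m$. If it were bounded, a subgroup of finite index in $\Gamma_0$ would lie in the $3$-adic closure of $\Gamma_E$, hence in its Zariski closure. This is excluded by Theorem \ref{thm:monodromy}. We fix $m$ so that all these orbits have at least $2c_1e!$ elements.

\emph{Step 2: the functions.}
Let $\kappa$ be the algebraic closure of $\Qbar(B)$ in $\Qbar(\bar Y')$. The fixed field of $G_0$ is the function field of $Y_\eta\otimes\kappa$. Choose generators $u_1=1,u_2,\ldots$ of the $\OO(M)$-module $\OO(M_m)$, finite in number and integral over $\ZZ[x]$. For a large integer $k$, let $V\subset\Qbar(\bar Y')$ be the $\kappa$-span of the functions $u_lx^\alpha$ with $|\alpha|\leq k$. Choose a basis $g_1,\ldots,g_n$ of $V$ among these functions. Some $e$ of the $x_i$ are algebraically independent over $\kappa$, and the $u_l$ span a field extension of degree $|G_0|$. Hence
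\begin{equation}\label{eq:n}
n\geq|G_0|\,k^e/e!.
\end{equation}
Call a basis of $V$ \emph{unimodular} if it is obtained from $g$ by a matrix in $\SL_n(\kappa)$.

\emph{Step 3: the estimate at a valuation.}
We claim that the following holds for $k$ large. For every valuation $|\cdot|$ of $\Qbar(\bar Y')$ trivial on $\Qbar$, of any rank and written multiplicatively, there is a unimodular basis with
\begin{equation}\label{eq:val}
|f_1\cdots f_n|\leq|x|^{-1}.
\end{equation}
If $|x|=1$, the basis $g$ will do. So let $|x|>1$. Below, $c$ denotes various constants which may depend on $m$, but not on $k$ or on the valuation.

A local equation of $D$ at the centre of the valuation has absolute value $|x|^{-1}$. So some component $E$ through the centre has a local equation $\rho$ with $|\rho|^a\leq|x|^{-1}$. Let $E'$ be the divisor above $E$ which contains the centre on $\bar Y'$, and let $G_1$ be its stabiliser in $G_0$.

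Put $j=3ak$, and choose a section $\sigma$ of $\OO(L)$ which does not vanish at the centre. For $k$ large, $\HH^1(\bar Y',j\pi^*(L-E))=0$ by Serre vanishing. So there is a section $\tau$ of $\OO(j\pi^*L)$ which agrees with $\sigma^j$ on the connected component of the scheme $j\pi^*E$ supported on $E'$, and vanishes on its other connected components. The function $\varepsilon=\tau/\sigma^j$ satisfies
\begin{equation}\label{eq:idem}
|\gamma(\varepsilon)-1|\leq|x|^{-3k}\quad(\gamma\in G_1),\qquad
|\gamma(\varepsilon)|\leq|x|^{-3k}\quad(\gamma\in G_0\setminus G_1).
\end{equation}

The matrix $(\gamma(u_l))_{\gamma\in G_1,\,l}$ has rank $|G_1|$ at every point of $M_m$, because $G_1$ acts freely. Its maximal minors therefore generate the unit ideal of $\OO(M_m)$, and one of them has absolute value at least $|x|^{-c}$. For the $|G_1|$ indices $l$ occurring in this minor, impose on $f\in V$ the $\kappa$-linear conditions
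\begin{equation}\label{eq:trace}
\sum_{\gamma\in G_0}\gamma(\varepsilon u_lf)=0.
\end{equation}
The left side is a function on $Y_\eta\otimes\kappa$ with poles bounded by $j\operatorname{div}(\sigma)+(k+c)D$. By \eqref{eq:c1}, for $k$ large the solutions form a subspace $V'$ of codimension at most $|G_1|c_1k^e$. By \eqref{eq:n} and the choice of $m$, this is at most $n/2$.

Let $\Lambda$ be the span of the $g_i$ over the valuation ring of $\kappa$. All $f\in\Lambda$ and $\gamma\in G_0$ satisfy $|\gamma(f)|\leq|x|^{k+c}$. If moreover $f\in V'$, then \eqref{eq:idem} and \eqref{eq:trace} give
\[
\Big|\sum_{\gamma\in G_1}\gamma(u_l)\gamma(f)\Big|\leq|x|^{-2k+c},
\]
and so $|f|\leq|x|^{-2k+c}$ by Cramer's rule. The module $\Lambda/(\Lambda\cap V')$ is finitely generated and torsion free over a valuation ring, hence free. Thus $\Lambda$ has a basis $f_1,\ldots,f_n$ of which at least half lies in $V'$. Multiplying $f_1$ by a unit makes it unimodular. Its product has absolute value at most $|x|^{n(-k+2c)/2}$, which proves \eqref{eq:val}.

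\emph{Step 4: specialisation.}
Fix such a $k$. Put $x_0=1$, and take any $i$ for which $x_i$ is non-zero on $\cY$. Consider the functions $z=(x_if_1\cdots f_n)^{-1}$, as $f$ runs over the unimodular bases. By \eqref{eq:val}, no valuation ring has them all in its maximal ideal. They therefore generate the unit ideal in the $\Qbar$-algebra which they generate. In other words, finitely many of them satisfy an identity $P_i(z)=1$, where $P_i$ is a polynomial over $\Qbar$ without constant term. Let $A_1,\ldots,A_q$ be the matrices of the bases which occur, for all $i$.

Let $B'$ be the normalisation of $B$ in $\kappa$, and let $\cY'$ be the closure of the image of $\bar Y'$ in $M_m\times B'$. After shrinking $B$, the $A_j$ are regular and (1) and (2) hold. Take a point of $\cY'(K)$, and choose $i$ with $|x_i|_v=|x|_v$. If one of the products in \eqref{eq:key} vanishes, there is nothing to prove. Otherwise $P_i(z)=1$ holds at the point, so $\max|z|_v\geq c_v^{-1}$. Here $c_v$ depends only on the coefficients of the $P_i$ and, for $v$ infinite, on their number. This proves (3).
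\end{proof}

\section{Counting integral points}\label{sec:count}

\subsection{Preliminary theorems}
We use two quantitative results. In the first, $|P|_v$ is the maximum norm for $v$ finite and the normalised Euclidean norm for $v$ infinite, and $h(P)=\sum_v\log|P|_v$. The height of a linear form is that of its vector of coefficients.

\begin{theorem}[Evertse \cite{Eve96}]\label{thm:evertse}
Let $n\geq2$ and $0<\delta<1$. For $v\in\bar S$, let $L_{1v},\ldots,L_{nv}$ be linear forms in $n$ variables over $K$, with determinant $1$ and heights at most $h_1$. The non-zero $P\in K^n$ with $h(P)\geq h_1$ and
\[
\sum_{v\in\bar S}\sum_{i=1}^n\log\frac{|L_{iv}(P)|_v}{|P|_v}<-(n+\delta)h(P)
\]
lie in at most $c(n,\delta)^s$ proper linear subspaces.
\end{theorem}

\begin{theorem}[Loher--Masser \cite{LM04}]\label{thm:northcott}
A number field $K$ has at most $c(h_0)^{[K:\QQ]}$ elements of height at most $h_0$.
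\end{theorem}

\subsection{Subvarieties of bounded degree}
Let $\Sigma_m(K,S)$ be the set of points $y\in M(K)$ which lift to $M_m(K)$ and satisfy $x(y)\in\OO_S^\nu$. For such a point, $h(y)=\sum_{v\in\bar S}\log|x(y)|_v$.

\begin{proposition}\label{prop:step}
For every $r\geq1$ there exist $m$, $C$ and a closed subset $T_r\subset M_{\Qbar}$ with the following properties.
\begin{enumerate}
\item No point of $T_r$ has Jacobian with endomorphism ring $\ZZ$.
\item Let $Y\subset M_{\Qbar}$ be irreducible and closed, of positive dimension and degree at most $r$, and not contained in $T_r$. For all $K$ and $S$, the set $\Sigma_m(K,S)\cap Y$ is covered by at most $C^s$ proper closed subsets of $Y$ of degree at most $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Such a variety $Y$ is the zero set of the space $b(Y)$ of polynomials of degree at most $r$ vanishing on it. In the Grassmannians of spaces of such polynomials, consider the constructible locus where the zero set in $M$ is irreducible of positive dimension. By Noetherian induction it is a finite union of bases $B$ of families, each of which is either not simple or satisfies the conclusions of Proposition \ref{prop:aux}. Let $m$ be the largest of the levels which occur.

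Let $T_r$ be the closure of the union of the fibres of the families which are not simple. By Lemma \ref{lem:hodge}(1), the Jacobian at the generic point of each component of $T_r$ has endomorphism ring larger than $\ZZ$. Endomorphisms specialise, so (1) holds.

Now let $Y$ be as in (2), and put $\Sigma=\Sigma_m(K,S)\cap Y$ and $b=b(Y)$. Then $b$ lies in the base of a simple family. In the rest of the proof, all constants depend only on $d$ and $r$.

\emph{The smallest points.}
We may assume that $\Sigma$ does not lie on a hypersurface of degree at most $r$ not containing $Y$. Let $\tau$ be the least number such that the same is true of $\{y\in\Sigma:h(y)\leq\tau\}$. The points with $h(y)<\tau$ lie on a single such hypersurface, and can be discarded. The space $b$ is the kernel of evaluation at boundedly many $K$-points of height at most $\tau$. Hence $b$ is defined over $K$, and $h(b)\ll\tau+1$.

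Use the notation of Proposition \ref{prop:aux}, and fix $b'$ above $b$. Replacing $K$ by an extension of bounded degree multiplies $s$ by a bounded factor. So, keeping the set $\Sigma$, we may assume that $b'$ and all the data are defined over $K$. The linear forms given by the rows of the $A_j(b')$ have coefficients of height $\ll\tau+1$.

The level covers are torsors under constant groups, so each $y\in\Sigma$ has a $K$-rational lift $y'\in Y'_{b'}$. Put $P(y)=g(y')\in\OO_S^n$. By Proposition \ref{prop:aux}(2),
\begin{equation}\label{eq:heights}
h(y)-O(\tau+1)\leq h(P(y))\ll h(y)+1.
\end{equation}
By Proposition \ref{prop:aux}(1), the points for which $P(y)$ lies in a given proper linear subspace lie in a proper closed subset of $Y$ of bounded degree. It therefore suffices to cover the vectors $P(y)$ by $C^s$ proper subspaces.

Divide $\Sigma$ into at most $q^s$ classes, according to an index $j$ attaining the minimum in \eqref{eq:key} at each $v\in\bar S$. Fix one class, and let $L_{1v},\ldots,L_{nv}$ be the corresponding forms. They have determinant $1$, and every point of the class satisfies
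\begin{equation}\label{eq:class}
\sum_{v\in\bar S}\sum_{i=1}^n\log|L_{iv}(P(y))|_v\leq-h(y)+O(1).
\end{equation}

\emph{Large points.}
Since $P(y)$ is $S$-integral, $\sum_{v\in\bar S}\log|P(y)|_v\geq h(P(y))$. By \eqref{eq:heights} and \eqref{eq:class}, there are constants $\delta>0$ and $C_1$ such that Theorem \ref{thm:evertse} applies to all $P(y)$ with $h(y)\geq C_1(\tau+1)$. These lie in at most $c(n,\delta)^s$ subspaces.

\emph{The remaining points.}
Let $h_0\geq1$ be a large constant. By Theorem \ref{thm:northcott}, at most $C^s$ points have $h(y)\leq h_0$. With $\tau_0=\max(\tau,h_0)$, we are left with the points for which
\[
\tau_0\leq h(y)\leq2C_1\tau_0.
\]
We may discard those at which some $L_{iv}(P(y))$ vanishes, as only boundedly many forms occur. These values have height $\ll\tau_0$, so the vector
\[
\lambda(y)=\big(\log|L_{iv}(P(y))|_v\big)_{i,v}\in\mathbb R^{ns}
\]
has $\ell^1$-norm $\ll\tau_0$. By comparing volumes, the ball containing these vectors is covered by $C^{s}$ sets of $\ell^1$-diameter at most $\tau_0/2n$.

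Suppose that $\lambda(y_1),\ldots,\lambda(y_n)$ lie in one of these sets, and that
\[
\Xi=\det(P(y_1),\ldots,P(y_n))\neq0.
\]
We have $|\Xi|_v\leq1$ for $v\notin\bar S$, and $\Xi=\det(L_{iv}(P(y_l)))_{i,l}$ for $v\in\bar S$. The product formula and \eqref{eq:class} give
\[
0\leq\log n!+\sum_{v\in\bar S}\sum_{i=1}^n\max_l\log|L_{iv}(P(y_l))|_v
\leq-h(y_1)+\frac{\tau_0}2+O(1).
\]
This is impossible if $h_0$ is large. So each of the $C^s$ sets accounts for a single proper subspace, which completes the proof.
\end{proof}

\begin{theorem}\label{thm:points}
There exist $m$, $C$ and a closed subset $T\subset M_{\Qbar}$, depending only on $d$, such that no point of $T$ has Jacobian with endomorphism ring $\ZZ$, and
\[
\#\big(\Sigma_m(K,S)\setminus T\big)\leq C^s
\]
for all $K$ and $S$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:step} to the components of $M_{\Qbar}$, then to the components of the resulting closed subsets, and so on. At each stage discard the components contained in the relevant $T_r$. The degree bound $r$ at each stage depends only on $d$, and after $\dim M$ stages only points remain. Let $T$ be the union of the sets $T_r$ used, and let $m$ be the largest of the levels used.
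\end{proof}

\section{The Shafarevich bound for plane curves}\label{sec:proofs}
We define $\Omega_d$ by removing from the moduli space of smooth plane curves the image of $T$, its Galois conjugates, and the locus of curves with a non-trivial automorphism. These sets are closed. Smooth plane curves of degree at least $4$ are not hyperelliptic, so a non-trivial automorphism gives an automorphism of the Jacobian other than $\pm1$. Hence $\Omega_d$ contains every curve whose Jacobian has endomorphism ring $\ZZ$. A very general plane curve has this property, since the monodromy of the universal family is Zariski dense in the symplectic group \cite{Bea86}. So $\Omega_d$ is dense.

Curves in $\Omega_d$ have no non-trivial twists. It therefore suffices to count $\Qbar$-isomorphism classes.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Take $m$ as in Theorem \ref{thm:points}, and put $N=3d(d-1)^2$. The group $\OO_S^*/\OO_S^{*N}$ has at most $N^s$ elements, so we may fix the class of $\Delta(F)$ in it. There is then one extension $K'/K$ of degree at most $N$ containing an $N$th root $\beta$ of $\Delta(F)$, for each $F$ under consideration. Let $S'$ be the set of places of $K'$ above $S$.

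The form $F'=\beta^{-d}F$ has $S'$-integral coefficients and discriminant $1$, and $Z_{F'}\cong Z_F$ over $K'$. By the assumption on the Galois action, $F'$ lifts to $U_m(K')$. Its invariants are $S'$-integral, so it defines a point of $\Sigma_m(K',S')$ outside $T$. This point determines the curve over $\Qbar$. As $\#\bar S'\leq Ns$, the result follows from Theorem \ref{thm:points}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a quantity \emph{polynomial} if it is at most $(2|D_K|N_S)^C$, with $C$ depending only on $d$ and $[K:\QQ]$.

Let $X_F$ have good reduction outside $S$. Its local models define an $\OO_S$-lattice in $K^3$, and a fractional ideal, namely the content of $F$ on this lattice. Over any localisation where both are free, $X_F$ is defined by a form with unit discriminant. This requires killing two ideal classes. By Minkowski's theorem each class contains an integral ideal of norm at most $|D_K|^{1/2}$. Add to $S$ the primes dividing these two ideals and those dividing $3d$, and call the resulting set $S_1$. Then $N_{S_1}$ is polynomial, and so is the number of possibilities for $S_1$. We may therefore fix $S_1$, and assume that $F$ is a form over $\OO_{S_1}$ with unit discriminant.

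Now $X_F$ and $Z_F$ are smooth and proper over $\OO_{S_1}$. Their cohomology modulo $m$ becomes trivial over an extension $K'/K$ of bounded degree which is unramified outside $S_1$. The discriminant of $K'$ is polynomial. The number of fields of degree $n$ with discriminant at most $B$ in absolute value is $O_n(B^{(n+2)/4})$ \cite{Sch95}. So the number of possibilities for $K'$ is polynomial.

For each $K'$, Theorem \ref{thm:uniform} bounds the number of curves by $C^{[K':K]\#\bar S_1}$. Since $\#\bar S_1\leq[K:\QQ]+\log_2N_{S_1}$, this is polynomial too. The theorem follows.
\end{proof}

\begin{remark}
The constructions of Sections \ref{sec:aux} and \ref{sec:count} use only that $M$ is affine, together with the conclusion of Theorem \ref{thm:monodromy}. The moduli space of smooth hypersurfaces is affine in every dimension. An analogue of Theorem \ref{thm:monodromy} would thus give the same bounds in arbitrary Hodge level. What is missing is a substitute for Section \ref{sec:rational}: we do not know that every singular degeneration of $\PP^n$ which arises produces a vanishing cycle on the cyclic cover.
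\end{remark}

\end{document}
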